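\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bb}{\mathbf b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\sN}{\mathsf N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[2]{\|#1\|_{\underline L^2(#2)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Quasilinear waves in random media]{Uniform lifespan and homogenization for quasilinear wave equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textit{Abstract}.
We study the undamped quasilinear wave equation $\rho(x/\e)u_{tt}-\dv D_FW(x/\e,\na u)=f$ in $\R^d$, $d\ge2$, for a random medium $(\rho,W)$ that is initially at rest. The existence time given by the classical theory tends to zero with the correlation length $\e$. Two regimes are treated.
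\begin{itemize}
\item[1).] \textbf{Large amplitude.} Let the equation be scalar, with $W$ uniformly convex, nearly quadratic at infinity, and of finite range of dependence. Almost surely, for small $\e$, the solution stays smooth on any time interval on which the homogenized solution is smooth, and it converges to that solution at an algebraic rate. Neither the force nor the contrast is assumed small.
\item[2).] \textbf{Small amplitude.} For a force of size $\mu$, the lifespan is at least $1/\mu$ up to a power of $|\log(\e\mu)|$. No condition at infinity is needed. The result extends to systems, such as nonlinear elasticity, whose linearization at rest has large-scale Lipschitz regularity.
\end{itemize}
The energy estimates involve time derivatives only. Spatial regularity is then recovered from the equation by the large-scale regularity theory of elliptic homogenization, with a loss that is shown to be smaller than $|\log\e|$.

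\section{Introduction}

\subsection{Quasilinear waves in a random medium}
Let $d\ge2$ and $m\ge1$. We consider the problem
\begin{equation}\label{eq}
\rho\Bigl(\frac x\e\Bigr)\p_t^2u-\dv A\Bigl(\frac x\e,\na u\Bigr)=f,\qquad u=0\quad\text{for }t\le0,
\end{equation}
for $u(t,x)\in\R^m$, $x\in\R^d$. Here $\rho(y)$ is the density, $W(y,F)$ is the stored energy and $A=D_FW$ is the stress. The force $f\in C_c^\infty(\R^{1+d})$ is deterministic and vanishes for $t\le0$. For $m=1$ this is the standard model for antiplane shear waves in a nonlinear composite. The following hypotheses will be used, with a fixed constant $\lambda\ge1$.

\begin{itemize}
\item[\textbf{(H1)}] The functions $\rho$ and $W$ are smooth, $W(y,0)=0$, $A(y,0)=0$, and
\[
\lambda^{-1}\le\rho\le\lambda,\qquad \lambda^{-1}I\le D_F^2W\le\lambda I .
\]
Each derivative of $\rho$ and of $D_F^2W$ in $(y,F)$ is bounded by a deterministic constant.
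\item[\textbf{(H2)}] The law of $(\rho,W)$ is invariant under translations of $y$ by $\Z^d$. The restrictions of $(\rho,W)$ to two sets of $y$ at distance at least $1$ are independent.
\item[\textbf{(H3)}] There are a deterministic $R_0<\infty$ and symmetric matrices $\lambda^{-1}I\le a_\infty(y)\le\lambda I$ such that
\[
|D_F^2W(y,F)-a_\infty(y)|\le\delta_0\qquad\text{for }|F|\ge R_0,
\]
where $\delta_0=\delta_0(d,\lambda)>0$ is the constant of Lemma \ref{small}.
\end{itemize}

Hypothesis (H3) holds whenever $D_F^2W(y,F)$ has a limit as $|F|\to\infty$, uniformly in $y$ and in the realization. An example is $W=\frac12a(y)F\cdot F+b(y)(\sqrt{1+|F|^2}-1)$, with $b\ge0$ of any size. Since $R_0$ is arbitrary, (H3) does not restrict the nonlinearity on any given bounded set of strains.

For $m=1$, under (H1) and (H2), the static problem has a deterministic, uniformly convex homogenized energy $\overline W$ \cite{DM}, and $\overline W\in C^\infty$ by \cite[Theorem 1.1]{AFK2}. Put $\overline A=D\overline W$ and $\overline\rho=\mathbb E\int_{(0,1)^d}\rho$. The expected limit of \eqref{eq} is
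\begin{equation}\label{hom}
\overline\rho\,\p_t^2\overline u-\dv\overline A(\na\overline u)=f,\qquad\overline u=0\quad\text{for }t\le0 .
\end{equation}
The first obstacle to proving this is existence. Solutions of \eqref{eq} may form shocks, and each spatial derivative of the equation produces a factor $1/\e$. One must therefore show that the microstructure does not create a singularity before the homogenized solution does.

\medskip
We briefly describe what is known. The homogenization of \emph{linear} wave equations is well understood: see \cite{BFM} for correctors and the role of the initial data, \cite{DLS,ALR} for long times in periodic media, and \cite{BG} for random media. For \emph{static} nonlinear equations, the qualitative theorem of Dal Maso and Modica \cite{DM} was quantified by Armstrong and Smart \cite{AS}, who also extended the Lipschitz estimate of Avellaneda and Lin \cite{AL} to random media. Armstrong, Ferguson and Kuusi \cite{AFK} proved such an estimate for differences of solutions. Optimal rates were obtained in \cite{FN,CG}.

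Much less is available for \emph{quasilinear waves}. The closest result that we know in random media is that of Nguetseng, Nnang and Svanstedt \cite{NNS}. Their equation contains a strong damping term $-\Delta\p_tu$, which removes the difficulty just described. Without damping, effective equations for layered periodic media were derived formally by LeVeque and Yong \cite{LY}, and large oscillations with a single phase were justified by Cheverry, Gu\`es and M\'etivier \cite{CGM}. For water waves over an oscillating bottom, a consistency analysis is given in \cite{GL}. For \eqref{eq} in a random medium of dimension $d\ge2$, we are not aware of any earlier proof of convergence, or of existence on a time interval independent of $\e$.

Our starting point is the method used by Li, Saut and Xu \cite{LSX} for a Boussinesq-like system over a strongly varying bottom. They estimate time derivatives, which commute with the topography, and then recover space derivatives from the equations. Earlier forms of this idea appear in \cite{MS,BM,MG}, and in \cite{AMM} for thin elastic plates. In those works the recovery step is a deterministic elliptic estimate with a uniform constant. No uniform estimate of this kind is available here, and most of our work goes into overcoming this.

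\subsection{Main results}
Under (H1), for each $\e$ and each realization, \eqref{eq} has a unique maximal smooth solution $u^\e$. We denote its lifespan by $T^\e\in(0,\infty]$. A random variable $\e_*>0$ will be called a \emph{threshold} if for every $q<\infty$ there is $C_q$ such that
\[
\PP[\e_*<\e]\le C_q\,\e^q\qquad\text{for all }\e>0 .
\]

\begin{theorem}[Uniform lifespan and homogenization]\label{thm1}
Let $d\ge2$, $m=1$, and assume {\rm(H1)--(H3)}. Let $T<\infty$, and let $\overline u\in C^\infty((-\infty,T]\times\R^d)$ be a compactly supported solution of \eqref{hom}. Then there are deterministic exponents $\theta=\theta(d,\lambda)\in(0,2/d)$ and $\beta>0$, and a threshold $\e_*$, such that for every $\e<\e_*$ one has $T^\e>T$ and
\begin{align}
\sup_{t\le T}\bigl(\|\na u^\e\|_{L^\infty}+\|\na\p_tu^\e\|_{L^\infty}\bigr)&\le|\log\e|^\theta,\label{lip}\\
\sup_{t\le T}\bigl(\|u^\e-\overline u\|_{L^2\cap L^\infty}+\|\p_tu^\e-\p_t\overline u\|_{L^2\cap L^\infty}\bigr)&\le\e^\beta .\label{rate}
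\end{align}
In particular, almost surely, $\liminf_{\e\to0}T^\e$ is at least the lifespan of the smooth solution of \eqref{hom}.
\end{theorem}

\begin{remark}
(1). The proof also gives an $L^2$ approximation of $\na u^\e$ by correctors; see \eqref{close}.

(2). Every smooth compactly supported solution $\overline u$ of the \emph{unforced} homogenized equation on $[0,T]$ is a limit of smooth solutions of the unforced heterogeneous equation on $[0,T]$. To see this, extend $\overline u$ smoothly so that it vanishes for $t\le-1$, and define $f$ by \eqref{hom}. Then $f=0$ for $t\ge0$, and the theorem applies after a shift in time.

(3). One cannot prescribe arbitrary smooth Cauchy data independent of $\e$ instead. Take a nonconstant periodic density $\rho(y_1)$ and
\[
W=\rho\,w(F_1/\rho)+\tfrac12(F_2^2+\dots+F_d^2),
\]
where $w(0)=w'(0)=0$, $w''>0$, $w''=1$ outside a compact set, and $w'''(0)\ne0$. Then (H1)--(H3) hold. Let $f=0$, and take the data $(cx_1,0)$ in the unit ball, with $c\ne0$ small. In the domain of determinacy, the variable $X=\int_0^{x_1}\rho(s/\e)\,ds$ turns the equation into $u_{tt}=\p_Xw'(u_X)$. The initial strain $u_X=c/\rho$ is nonconstant and has period $\e\overline\rho$. By Lax's theorem \cite{Lax} and scaling, the solution breaks down at a time $O(\e)$.

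(4). Hypothesis (H3) is used only in Step 2 of Lemma \ref{small}. We do not know whether it can be removed from Theorem \ref{thm1}.
\end{remark}

The second result uses only a property of the linear medium $a(y)=D_F^2W(y,0)$. Below, $\underline L^2$ denotes the $L^2$ norm normalized by the volume.

\begin{itemize}
\item[\textbf{(R)}] There are $\sigma,C>0$ and random variables $X_z$, $z\in\Z^d$, with $\PP[X_z>s]\le C\exp(-s^\sigma)$, such that every solution of $\dv(a\na v)=0$ in $B_R(z)$ satisfies
\[
\av{\na v}{B_r(z)}\le C\av{\na v}{B_R(z)}\qquad\text{for }X_z\le r\le R .
\]
\end{itemize}
For $m=1$, (R) follows from (H1) and (H2), by Lemma \ref{linlip} applied to the energy $\frac12aF\cdot F$. For $m>1$ we keep it as a hypothesis. Classes of random elliptic systems that satisfy it are given in \cite{GNO}.

\begin{theorem}[Long time existence for small amplitude]\label{thm2}
Let $d\ge2$, $m\ge1$, assume {\rm(H1)} and {\rm(R)}, and put $\kappa=d(2+d/\sigma)$. Given $f$, there is a threshold $\e_*$ with the following property. If $\e<\e_*$, and $\mu\in(0,1)$ satisfies $\mu|\log(\e\mu)|^{2\kappa}\le1$, then the solution of \eqref{eq} with force $\mu f$ satisfies
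\[
T^\e>T_\mu:=\frac1{\mu|\log(\e\mu)|^{\kappa}},\qquad
\sup_{t\le T_\mu}\bigl(\|\na u^\e\|_{L^\infty}+\|\na\p_tu^\e\|_{L^\infty}\bigr)\le\mu|\log(\e\mu)|^\kappa .
\]
Moreover, for every $k\ge0$ one has $\|\p_t^{k+1}u^\e\|_{L^2}+\|\na\p_t^ku^\e\|_{L^2}\le C_k\mu$ on $[0,T_\mu]$, with $C_k$ deterministic and independent of $\e$ and $\mu$.
\end{theorem}

\begin{remark}
The strains in Theorem \ref{thm2} are small, so global convexity is not a real restriction. In elasticity, $m=d$, the energy is defined near $F=0$, and $aF\cdot F\ge c|\operatorname{sym}F|^2$. Adding the null Lagrangian $\frac c4((\operatorname{tr}F)^2-\operatorname{tr}F^2)$ leaves the equation unchanged and gives $aF\cdot F\ge\frac c2|F|^2$. Cutting off $W-\frac12aF\cdot F$ outside a small ball then gives the convexity required in (H1).
\end{remark}

\subsection{Difficulties and strategies}
Randomness causes two difficulties.
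\begin{itemize}
\item[(i)] \emph{No accurate expansion.} Stationary correctors exist in general only up to a finite order. One cannot construct an approximate solution of arbitrarily high accuracy and perturb around it.
\item[(ii)] \emph{No uniform Lipschitz bound.} Among the $\e^{-d}$ cells crossed by the wave there are atypical clusters, of up to about $|\log\e|$ cells, which can concentrate the strain. So the quantity $\Lambda=\|\na u_t\|_{L^\infty}$, which governs the energy estimates, cannot be expected to stay bounded as $\e\to0$.
\end{itemize}

\noindent$\bullet$ \textbf{Strategies of proofs}

\smallskip
\textbf{(1).} For Theorem \ref{thm1} we use a continuity argument with the unbounded ansatz $\Lambda\le|\log\e|^\theta$, $\theta<1$. A tame estimate in the time variable shows that the energies of all time derivatives grow at most like $e^{C\Lambda t}=\e^{-o(1)}$. This loss is harmless against any positive power of $\e$, so a relative energy argument gives an algebraic rate of convergence.

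The rate bounds the averages of $|\na u|^2$ and $|\na u_t|^2$ on a mesoscopic scale by a constant that \emph{does not depend on the ansatz}. We carry this bound down to the scale $\e L$, where $L$ is slightly larger than $|\log\e|^{1/d}$, in a bounded number of steps. Below that scale a deterministic estimate loses a factor $L^{2-2\alpha}$, where $\alpha>0$ is the De Giorgi--Nash exponent. Since $2-2\alpha<d$, this improves the ansatz.

\textbf{(2).} For Theorem \ref{thm2} we use the same energy estimate, and recover spatial regularity by perturbing the linear operator $\dv(a(x/\e)\na\,\cdot\,)$.

\section{Preliminary}

\subsection{Notations}
We write $u=u^\e$, $u_k=\p_t^ku$, $f_k=\p_t^kf$ and $\rho^\e=\rho(x/\e)$. Similarly, $W^\e(F)$, $A^\e(F)$ and $DA^\e(F)$ stand for $W$, $A$ and $D_FA$ evaluated at $(x/\e,F)$. The norm and the inner product of $L^2(\R^d)$ are $\|\cdot\|$ and $(\cdot\,|\,\cdot)$. We set $\|g\|_{\underline L^p(U)}=|U|^{-1/p}\|g\|_{L^p(U)}$, and $[g]_{\gamma,U}$ is the H\"older seminorm of exponent $\gamma$ on $U$.

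Constants $C$, and those implicit in $\lesssim$, are deterministic and independent of $\e$, $\mu$ and $t$. The statement $Y\le\e^{-o(1)}$ means that for each $\nu>0$ one has $Y\le\e^{-\nu}$ when $\e$ is below a deterministic number. The phrase ``for small $\e$'' also refers to a deterministic bound.

By (H1), $|\na_yA(y,F)|\lesssim|F|$. Moreover,
\begin{equation}\label{mean}
A(y,F)-A(y,G)=\Bigl(\int_0^1D_FA(y,G+s(F-G))\,ds\Bigr)(F-G).
\end{equation}
Thus solutions of the nonlinear elliptic equation, and differences of solutions, satisfy linear equations with ellipticity constant $\lambda$.

\subsection{Technical lemmas}
We first list classical elliptic estimates; see \cite[Chapter 8]{GT} and \cite{GM}.

\begin{lemma}\label{ell}
Let $\bb$ be symmetric and measurable, with $\lambda^{-1}I\le\bb\le\lambda I$. Let $v\in H^1(B_R)$ solve $\dv(\bb\na v)=\dv g+h$.

{\rm(1)} If $v\in H^1_0(B_R)$, then
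\begin{equation}\label{H10}
\av{\na v}{B_R}\lesssim\av g{B_R}+R\|h\|_{L^\infty}.
\end{equation}

{\rm(2) (Caccioppoli)} If $g=0$, then for every constant $c$,
\begin{equation}\label{cacc}
\av{\na v}{B_{R/2}}\lesssim R^{-1}\av{v-c}{B_R}+R\|h\|_{L^\infty}.
\end{equation}

{\rm(3) (De Giorgi--Nash)} If $m=1$, there is $\alpha=\alpha(d,\lambda)\in(0,\frac12)$ such that
\begin{equation}\label{DG}
\|v\|_{L^\infty(B_{R/2})}+R^\alpha[v]_{\alpha,B_{R/2}}\lesssim\av v{B_R}+R\|g\|_{\underline L^{2d}(B_R)}+R^2\|h\|_{L^\infty}.
\end{equation}
If also $g=0$, then \eqref{cacc}, \eqref{DG} and Poincar\'e's inequality give
\begin{equation}\label{morrey}
\av{\na v}{B_r}\lesssim(R/r)^{1-\alpha}\bigl(\av{\na v}{B_R}+R\|h\|_{L^\infty}\bigr),\qquad0<r\le R .
\end{equation}

{\rm(4) (Schauder)} If $\gamma\in(0,1)$ and $R^\gamma[\bb]_{\gamma,B_R}\le M$, then
\begin{equation}\label{schauder}
\|\na v\|_{L^\infty(B_{R/2})}+R^\gamma[\na v]_{\gamma,B_{R/2}}\le C_{M,\gamma}\bigl(\av{\na v}{B_R}+\|g\|_{L^\infty}+R^\gamma[g]_{\gamma,B_R}+R\|h\|_{L^\infty}\bigr).
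\end{equation}
The constants in {\rm(1)--(3)} depend only on $d$, $m$ and $\lambda$.
\end{lemma}

The next lemma contains the two results of static homogenization on which we rely. Part (1) is the flux estimate of \cite[Theorem 11.10]{AKM}, specialized to affine boundary data and combined with Chebyshev's inequality; see also \cite[Theorem 2.1]{AFK}. Part (2) is \cite[Theorem 1.2]{AFK} combined with Poincar\'e's inequality.

\begin{lemma}\label{static}
Let $m=1$, assume {\rm(H1)} and {\rm(H2)}, and let $M\ge1$.

{\rm(1)} Let $Q_0=(0,1)^d$. For an integer $\sN\ge1$ and $F\in\R^d$, let $\chi_F\in H^1_0(Q_0)$ solve $\dv A(\sN x,F+\na\chi_F)=0$. There are $\beta_1,C>0$ such that, with probability at least $1-C\exp(-\sN^{\beta_1})$,
\begin{equation}\label{flux}
\sup_{|F|\le M}\bigl\|A(\sN\,\cdot\,,F+\na\chi_F)-\overline A(F)\bigr\|_{H^{-1}(Q_0)}\le C\sN^{-\beta_1}.
\end{equation}

{\rm(2)} Let $\sigma\in(0,d)$. There are a constant $C$ and a random variable $X$, with $\mathbb E\exp((X/C)^\sigma)\le2$, such that the following holds. If $w,w'\in H^1(B_R)$ solve $\dv A(y,\na w)=\dv A(y,\na w')=0$, and $\av{\na w}{B_R},\av{\na w'}{B_R}\le M$, then
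\[
\av{\na(w-w')}{B_r}\le C\av{\na(w-w')}{B_R}\qquad\text{for }X\le r\le R/2 .
\]
\end{lemma}

We need the following linearized form of part (2). An estimate of this type is also given in \cite{AFK}; we include the short derivation.

\begin{lemma}\label{linlip}
Let $m=1$, assume {\rm(H1)} and {\rm(H2)}, and fix $\sigma\in(0,d)$. For each $M\ge1$ there are $C_M\ge1$ and a random variable $X^M$, with $\mathbb E\exp((X^M/C_M)^\sigma)\le2$, such that the following holds. If $w,v\in H^1(B_R)$ satisfy
\[
\dv A(y,\na w)=0,\qquad\dv\bigl(D_FA(y,\na w)\na v\bigr)=0,\qquad\av{\na w}{B_R}\le M,
\]
then for $X^M\le r\le R$,
\[
\av{\na w}{B_r}\le C_M\av{\na w}{B_R},\qquad\av{\na v}{B_r}\le C_M\av{\na v}{B_R}.
\]
\end{lemma}

\begin{proof}
The case $r>R/2$ is trivial. Otherwise we use Lemma \ref{static}(2) with $M+1$ in place of $M$. The choice $w'=0$ gives the first estimate.

For the second, let $w^s$ solve the nonlinear equation with $w^s-w-sv\in H_0^1(B_R)$, and put $v^s=(w^s-w)/s$. By \eqref{mean}, $\dv(\bb^s\na v^s)=0$, where $\bb^s=\int_0^1D_FA(y,\na w+\tau s\na v^s)\,d\tau$. By \eqref{H10}, $\av{\na v^s}{B_R}\lesssim\av{\na v}{B_R}$. Hence $\bb^s\to D_FA(y,\na w)$ in $L^2$ as $s\to0$. Every weak limit of $v^s$ in $H^1$ therefore solves the same Dirichlet problem as $v$, so $v^s\rightharpoonup v$. For small $s$, Lemma \ref{static}(2) applies to $w^s$ and $w$. Divide its conclusion by $|s|$ and use weak lower semicontinuity.
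\end{proof}

\subsection{A priori estimates on the time derivatives}
In this subsection only (H1) is assumed. Define
\[
e_k(t)=\|u_{k+1}(t)\|+\|\na u_k(t)\|,\qquad S_N(t)=\sup_{s\le t}\sum_{k=0}^Ne_k(s).
\]
It is essential for us that the exponent in \eqref{tame} below is linear in $\Lambda$.

\begin{prop}\label{energy}
Let $u$ be a smooth compactly supported solution of \eqref{eq} on $(-\infty,T']\times\R^d$, and suppose that $|\na u_1|\le\Lambda$ there, for some $\Lambda>0$. Then for $N\ge0$ and $0\le t\le T'$,
\begin{equation}\label{tame}
e_N(t)\le C_Ne^{C_N\Lambda t}\sum_{k=0}^N\Lambda^{N-k}\int_0^t\|f_k(s)\|\,ds .
\end{equation}
Moreover, with $S=S_{2d+2}(t)$,
\begin{equation}\label{sup}
\|u_k(t)\|_{C^{1/2}(\R^d)}\le C\bigl(S+\Lambda^{1-1/d}S^{1/d}\bigr),\qquad k=1,2,3 .
\end{equation}
The constants depend only on $N,d,m,\lambda$ and the bounds on the derivatives of $A$ in $F$.
\end{prop}

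\begin{proof}
\textbf{Step 1. Scaling.} The function $\Lambda u(t/\Lambda,x/\Lambda)$ solves \eqref{eq} with $\Lambda\e$ in place of $\e$ and with force $\Lambda^{-1}f(t/\Lambda,x/\Lambda)$. This change multiplies both $e_k$ and $\int\|f_k\|\,ds$ by $\Lambda^{d/2-k}$. No derivative in $y$ will be used, so it suffices to prove \eqref{tame} for $\Lambda=1$.

\textbf{Step 2. Commutators.} Put $\bb=DA^\e(\na u)$ and $g=\na u_1$. For $k\ge1$,
\begin{equation}\label{eqk}
\rho^\e u_{k+2}-\dv(\bb\na u_k+R_k)=f_k,\qquad R_k=\p_t^k\bigl(A^\e(\na u)\bigr)-\bb\na u_k .
\end{equation}
By the chain rule, both $R_k$ and $\p_tR_k$ are sums of terms
\[
D^lA^\e(\na u)[\p_t^{j_1}g,\dots,\p_t^{j_l}g],\qquad l\ge2,\quad n:=j_1+\dots+j_l\le k-1 .
\]
Fix $x$. Since $|g|\le1$, the Gagliardo--Nirenberg inequality on the half-line $(-\infty,t)$ gives
\[
\|\p_t^jg\|_{L^{2n/j}(-\infty,t)}\lesssim\|\p_t^ng\|_{L^2(-\infty,t)}^{j/n},\qquad 0\le j\le n,\quad n\ge1 .
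\]
By H\"older's inequality, each of the terms above is bounded in $L^2(-\infty,t)$ by $C\|\p_t^ng\|_{L^2(-\infty,t)}$. This is also true for $n=0$. We square and integrate in $x$. Using also $\|R_k(t)\|^2\le2\int_0^t\|R_k\|\|\p_tR_k\|\,ds$, we get
\begin{equation}\label{Rk}
\|R_k(t)\|^2+\int_0^t\|\p_tR_k\|^2ds\lesssim\int_0^tS_k^2\,ds .
\end{equation}

\textbf{Step 3. Energy identities.} Multiplying \eqref{eqk} by $u_{k+1}$ gives
\[
\frac d{dt}\Bigl[\tfrac12(\rho^\e u_{k+1}|u_{k+1})+\tfrac12(\bb\na u_k|\na u_k)+(R_k|\na u_k)\Bigr]
=\tfrac12(\p_t\bb\,\na u_k|\na u_k)+(\p_tR_k|\na u_k)+(f_k|u_{k+1}),
\]
where $|\p_t\bb|\lesssim1$. For $k=0$ we use $\frac d{dt}\int(\frac12\rho^\e|u_1|^2+W^\e(\na u))=(f|u_1)$. Integrate in time, sum over $k\le N$, and apply \eqref{Rk} and Young's inequality. This yields
\[
S_N(t)^2\lesssim\int_0^tS_N^2\,ds+\Bigl(\sum_{k\le N}\int_0^t\|f_k\|\,ds\Bigr)^2 .
\]
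Gronwall's lemma gives \eqref{tame}.

\textbf{Step 4. Proof of \eqref{sup}.} Let $\Lambda$ be arbitrary again, and let $I=(t-1,t)$. For fixed $x$ and $j\le2$, interpolation between $C^0(I)$ and $C^{jd}(I)$, followed by the Sobolev embedding, gives
\[
|\p_t^jg(t,x)|\lesssim\Lambda^{1-1/d}\|g(\cdot,x)\|_{H^{2d+1}(I)}^{1/d}.
\]
Raising this to the power $2d$ and integrating in $x$, we find $\|\na u_{j+1}(t)\|_{L^{2d}}\lesssim\Lambda^{1-1/d}S^{1/d}$. Since $\|u_{j+1}(t)\|\le S$, Morrey's inequality gives \eqref{sup}.
\end{proof}

For fixed $\e$, the pair $(u_t,\na u)$ solves a quasilinear symmetric hyperbolic system with smooth coefficients. The classical theory \cite{HKM,Majda} provides the unique maximal smooth solution. It is supported in $|x|\le R_f+\lambda t$ if $f$ is supported in $|x|\le R_f$. If $T^\e<\infty$, then some derivative of $u$ of order one or two is unbounded on $[0,T^\e)\times\R^d$. We use this criterion in the following form.

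\begin{lemma}\label{cont}
If $T^\e<\infty$ and $\gamma\in(0,\frac12]$, then $\|\na u_1\|_{L^\infty}+\|\na u\|_{C^\gamma}$ is unbounded on $[0,T^\e)$.
\end{lemma}

\begin{proof}
Suppose that it is bounded. By Proposition \ref{energy}, $u_1$ and $u_2$ are bounded in $C^{1/2}$. In nondivergence form, \eqref{eq} is then an elliptic system for $u(t)$ whose coefficients $DA^\e(\na u)$ and right-hand side are bounded in $C^\gamma$. Schauder's estimate bounds $\na^2u$, with a constant depending on $\e$. This contradicts the classical criterion.
\end{proof}

In both proofs, spatial regularity will be recovered from the two elliptic equations
\begin{equation}\label{two}
\dv A^\e(\na u)=h_0:=\rho^\e u_2-f,\qquad\dv\bigl(DA^\e(\na u)\na u_1\bigr)=h_1:=\rho^\e u_3-f_1 .
\end{equation}

\section{Proof of Theorem \ref{thm1}}

In this section the constants may depend on $\overline u$, $f$ and $T$. With $\alpha$ as in Lemma \ref{ell}, we fix
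\begin{equation}\label{param}
\frac{2-2\alpha}{d-\alpha}<\theta<\frac2d,\qquad\sigma=d-\frac\alpha2,\qquad n=\lceil1/\e\rceil,\qquad L=(\log n)^{\frac1{d-\alpha}},\qquad\sN=\lfloor\sqrt n\rfloor .
\end{equation}
The interval for $\theta$ is nonempty because $d>1$, and $\theta<1$ because $d\ge2$. We consider $T'\le T$ with $T'<T^\e$, and make the ansatz
\begin{equation}\label{ansatz}
\|\na u_1(t)\|_{L^\infty}\le\Lambda:=|\log\e|^\theta\qquad\text{for }t\le T' .
\end{equation}
Since $\theta<1$, Proposition \ref{energy} gives
\begin{equation}\label{subpoly}
\Lambda+S_{2d+2}(t)+\|h_0(t)\|_{L^\infty}+\|h_1(t)\|_{L^\infty}\le\e^{-o(1)}\qquad\text{for }t\le T'.
\end{equation}

\subsection{Comparison with the homogenized solution}
Let $\Omega_n^1$ be the event that, for all $z\in\Z^d$ with $|z|\le n^2$, the medium translated by $z$ satisfies \eqref{flux} with $M=1+\|\na\overline u\|_{L^\infty}$, and also
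\begin{equation}\label{density}
\Bigl|\sN^{-d}\int_{(0,\sN)^d}\rho\,dy-\overline\rho\Bigr|\le\sN^{-1/2}.
\end{equation}
The integrals of $\rho$ over the unit cubes split into $2^d$ families of independent variables. By Hoeffding's inequality, \eqref{density} fails with probability at most $C\exp(-\sN/C)$. With Lemma \ref{static}(1) and a union bound, this gives $1-\PP[\Omega_n^1]\le C_qn^{-q}$ for every $q$.

\begin{prop}\label{compare}
There is $\beta_3\in(0,1)$ such that on $\Omega_n^1$, under \eqref{ansatz}, for small $\e$ and $t\le T'$,
\begin{equation}\label{close}
\|u-\overline u\|+\|u_t-\overline u_t\|+\|\na u-\na\overline u-\na\chi\|\le\e^{\beta_3},
\end{equation}
where $\chi$ is the corrector defined in Step 1 below.
\end{prop}

\begin{proof}
\textbf{Step 1. The corrector.} Put $\ell=\e\sN\lesssim\e^{1/2}$, and partition $\R^d$ into the cubes $Q=\ell(z+Q_0)$, $z\in\Z^d$. Let $F_Q(t)$ be the mean of $\na\overline u(t)$ over $Q$. On each cube, define $\chi(t)\in H^1_0(Q)$ by
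\[
\dv A^\e(F_Q(t)+\na\chi(t))=0 .
\]
Then $\chi$ vanishes for $t\le0$, and outside a fixed bounded set. By \eqref{mean} and \eqref{H10}, which also holds on cubes,
\[
\av{\na\chi(t)-\na\chi(t')}Q\lesssim|F_Q(t)-F_Q(t')| .
\]
So $\chi$ is Lipschitz in time with values in $H^1(\R^d)$. With Poincar\'e's inequality on each cube, we get for almost every $t$
\begin{equation}\label{chi}
\|\na\chi_t\|\lesssim1,\qquad\|\chi_t\|\lesssim\ell .
\end{equation}

\textbf{Step 2. The residual.} Let $w=\overline u+\chi$. By \eqref{hom},
\[
\mathcal R:=\rho^\e\overline u_{tt}-\dv A^\e(\na w)-f=(\rho^\e-\overline\rho)\overline u_{tt}-\dv\bigl(A^\e(\na w)-\overline A(\na\overline u)\bigr).
\]
We claim that, for some $\beta_2\in(0,\frac14]$,
\begin{equation}\label{res}
|\langle\mathcal R,\zeta\rangle|\lesssim\e^{\beta_2}\|\zeta\|_{H^1}\qquad\text{for }\zeta\in H^1(\R^d).
\end{equation}
Only the cubes that meet the support of $\overline u$ contribute. For small $\e$, the estimates defining $\Omega_n^1$ apply to all of them.

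By \eqref{density} and Poincar\'e's inequality,
\[
\Bigl|\int_Q(\rho^\e-\overline\rho)\psi\Bigr|\lesssim\ell\int_Q|\na\psi|+\sN^{-1/2}\int_Q|\psi| .
\]
Taking $\psi=\overline u_{tt}\zeta$ and summing over $Q$ bounds the density term.

In the flux term, replacing $\na\overline u$ by $F_Q$ on each cube costs $C\ell\|\na\zeta\|$. It remains to estimate $\int_Q\mathbf q\cdot\na\zeta$, where $\mathbf q=A^\e(F_Q+\na\chi)-\overline A(F_Q)$. Rescale $Q$ to $Q_0$, and subtract from $\zeta$ its mean. The field $\mathbf q$ is divergence free, and $\|\mathbf q\|_{H^{-1}(Q_0)}\lesssim\sN^{-\beta_1}$. The global Meyers estimate \cite[Appendix C]{AKM} gives $\|\mathbf q\|_{L^p(Q_0)}\lesssim1$ for some $p=p(d,\lambda)>2$.

Take $\eta\in C_c^\infty(Q_0)$ equal to $1$ at distance more than $s$ from $\p Q_0$, with $|\na^j\eta|\lesssim s^{-j}$ for $j\le2$. Since $\int\mathbf q\cdot\na(\eta\zeta)=0$,
\[
\Bigl|\int_{Q_0}\mathbf q\cdot\na\zeta\Bigr|
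=\Bigl|\int_{Q_0}(1-\eta)\mathbf q\cdot\na\zeta-\int_{Q_0}\zeta\,\mathbf q\cdot\na\eta\Bigr|
\lesssim\bigl(s^{\frac12-\frac1p}+s^{-2}\sN^{-\beta_1}\bigr)\|\na\zeta\|_{L^2(Q_0)} .
\]
Choose $s=\sN^{-\beta_1/4}$, scale back, and sum over the cubes by the Cauchy--Schwarz inequality. This proves \eqref{res}.

\textbf{Step 3. Relative energy.} We use the relative energy method of Dafermos and DiPerna \cite{Daf,DiP}. The energy is expanded around the exact solution, so that no pointwise bound on $\chi$ is needed. Set
\[
H(t)=\int\tfrac12\rho^\e|\overline u_t-u_t|^2+W^\e(\na w)-W^\e(\na u)-A^\e(\na u)\cdot(\na w-\na u)\,dx .
\]
This function is Lipschitz, $H(0)=0$, and $H$ is comparable to $\|\overline u_t-u_t\|^2+\|\na w-\na u\|^2$. Put
\[
\zeta=w_t-u_t,\qquad Z=A^\e(\na w)-A^\e(\na u)-DA^\e(\na u)(\na w-\na u).
\]
The derivative of the kinetic part of $H$ is $(\rho^\e(\overline u_{tt}-u_{tt})\,|\,\zeta-\chi_t)$. Since $DA^\e$ is symmetric, the derivative of the potential part is $(A^\e(\na w)-A^\e(\na u)\,|\,\na\zeta)+(Z\,|\,\na u_t)$. Adding the two and using \eqref{eq}, we obtain
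\[
H'=(Z\,|\,\na u_t)+\langle\mathcal R,\zeta\rangle-(\rho^\e(\overline u_{tt}-u_{tt})\,|\,\chi_t).
\]
By (H1), $|Z|\lesssim|\na w-\na u|^2$. Hence \eqref{ansatz}, \eqref{chi} and \eqref{res} give
\[
H'\le C\Lambda H+C\e^{\beta_2}(1+S_1).
\]
Both $e^{C\Lambda T}$ and $S_1$ are at most $\e^{-o(1)}$, so $H\le\e^{\beta_2}\e^{-o(1)}$. The bound on $u-\overline u$ follows by integration in time. Thus \eqref{close} holds with $\beta_3=\beta_2/3$.
\end{proof}

\subsection{Recovery of spatial regularity on large scales}

\begin{prop}\label{large}
There are a constant $M_*$ and events $\Omega_n\subset\Omega_n^1$, with $1-\PP[\Omega_n]\le C_qn^{-q}$ for every $q$, such that the following holds. On $\Omega_n$, under \eqref{ansatz}, for small $\e$, $t\le T'$ and $x_0\in\e\Z^d$,
\begin{equation}\label{largeest}
\av{\na u(t)}{B_{\e L}(x_0)}+\av{\na u_1(t)}{B_{\e L}(x_0)}\le M_* .
\end{equation}
\end{prop}

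\begin{proof}
By finite speed of propagation we may assume that $|x_0|\le1/\e$. All balls are centered at $x_0$, and we write
\[
D(r)=\av{\na u}{B_r}+\av{\na u_1}{B_r}.
\]

\textbf{Step 1. The initial scale.} Let $\beta_4=\beta_3/(1+d/2)$ and $r_0=\e^{\beta_4}$. For $k=0,1$, \eqref{close} and the smoothness of $\overline u$ give
\[
\av{u_k-\p_t^k\overline u(t,x_0)}{B_{2r_0}}\lesssim r_0^{-d/2}\e^{\beta_3}+r_0\lesssim r_0 .
\]
By \eqref{subpoly}, $r_0\|h_k\|_{L^\infty}\le1$ for small $\e$. Applying \eqref{cacc} to the equations \eqref{two}, we get $D(r_0)\le M_0$, with $M_0$ deterministic and independent of $\e$.

\textbf{Step 2. The event $\Omega_n$.} Fix an integer $J$ such that $\beta_4(1+1/d)^J\ge1$. With the constants of Lemma \ref{linlip}, define
\[
M_{j+1}=C_{M_j+1}(M_j+1)+1,\qquad r_{j+1}=\max\bigl(\e L,\,r_j^{1+1/d}\bigr),\qquad0\le j<J .
\]
For small $\e$ the sequence $r_j$ is nonincreasing and $r_J=\e L$. The numbers $J$ and $M_j$ do not depend on $\e$.

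Let $X=\max_{j<J}X^{M_j+1}$, and let $X_z$ be the same variable for the medium translated by $z$. Set
\[
\Omega_n=\Omega_n^1\cap\{X_z\le L\text{ for all }z\in\Z^d\text{ with }|z|\le n^2\}.
\]
The second event fails with probability at most $Cn^{2d}\exp(-L^\sigma/C)$. By \eqref{param}, $L^\sigma$ is a power of $\log n$ with exponent larger than $1$. So this probability is $O(n^{-q})$ for every $q$.

\textbf{Step 3. Induction on the scale.} Suppose that $j<J$ and $D(r_j)\le M_j$, and write $r=r_j$. Let $w\in u+H_0^1(B_r)$ and $v\in u_1+H_0^1(B_r)$ solve
\[
\dv A^\e(\na w)=0,\qquad\dv\bigl(DA^\e(\na w)\na v\bigr)=0 .
\]
By \eqref{mean} and \eqref{H10}, $\av{\na(u-w)}{B_r}\lesssim r\|h_0\|_{L^\infty}$. Next,
\[
\dv\bigl(DA^\e(\na w)\na(u_1-v)\bigr)=h_1+\dv\bigl((DA^\e(\na w)-DA^\e(\na u))\na u_1\bigr).
\]
Hence \eqref{H10} and \eqref{ansatz} give $\av{\na(u_1-v)}{B_r}\lesssim r\|h_1\|_{L^\infty}+\Lambda r\|h_0\|_{L^\infty}$. Since $r\le\e^{\beta_4}$, it follows from \eqref{subpoly} that, for small $\e$,
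\[
\av{\na(u-w)}{B_r}+\av{\na(u_1-v)}{B_r}\le r^{1/2}\le1 .
\]
In particular, $\av{\na w}{B_r}+\av{\na v}{B_r}\le M_j+1$. As $r_{j+1}/\e\ge L\ge X_{x_0/\e}$, we can apply Lemma \ref{linlip} after rescaling. Using $r/r_{j+1}\le r^{-1/d}$, we get
\[
D(r_{j+1})\le C_{M_j+1}(M_j+1)+(r/r_{j+1})^{d/2}r^{1/2}\le M_{j+1}.
\]
After $J$ steps we obtain \eqref{largeest} with $M_*=M_J$.
\end{proof}

\subsection{Recovery of spatial regularity on small scales}
The next lemma is deterministic. Its difficulty is that the coefficient $D_FA(y,\na U)$ may oscillate on a scale much smaller than $1$ when $\na U$ is large. We use (H3) to bound that scale from below. The argument is a form of the linearization at infinity of Chipot and Evans \cite{CE}.

\begin{lemma}\label{small}
There is $\delta_0=\delta_0(d,\lambda)>0$ such that the following holds under {\rm(H1)} and {\rm(H3)}, for $m=1$. Let $R\ge2$, and let $U,V\in C_c^\infty(\R^d)$ satisfy
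\[
\dv A(y,\na U)=\tilde h_0,\qquad\dv\bigl(D_FA(y,\na U)\na V\bigr)=\tilde h_1,\qquad\|\tilde h_0\|_{L^\infty}+\|\tilde h_1\|_{L^\infty}\le1/R .
\]
Suppose that $\av{\na U}{B_R(y)}+\av{\na V}{B_R(y)}\le M$ for all $y\in\R^d$. Then
\[
\|\na U\|_{C^\alpha(\R^d)}\le CR^{1-\alpha},\qquad\|\na V\|_{L^\infty}\le CR^{2-2\alpha},
\]
where $C$ depends on $M$ and on the constants in {\rm(H1)} and {\rm(H3)}, but not on $R$.
\end{lemma}

\begin{proof}
Put $K=R^{1-\alpha}$ and $\bb=D_FA(y,\na U)$.

\textbf{Step 1. Estimate of $\na U$.} By \eqref{morrey}, $\av{\na U}{B_1(y)}\lesssim K$ for all $y$. Differentiating the equation gives
\begin{equation}\label{diff}
\dv(\bb\na\p_iU)=\dv g_i,\qquad g_i=\tilde h_0\mathbf e_i-(\p_{y_i}A)(y,\na U),\qquad|g_i|\lesssim1+|\na U|,
\end{equation}
where $\mathbf e_i$ is the $i$th basis vector. Apply \eqref{DG} on all unit balls, and interpolate $L^{2d}$ between $L^2$ and $L^\infty$. This gives
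\[
\|\na U\|_{C^\alpha}\lesssim K+K^{1/d}\|\na U\|_{L^\infty}^{1-1/d}.
\]
The left-hand side is finite, so Young's inequality yields $\|\na U\|_{C^\alpha}\lesssim K$.

\textbf{Step 2. Oscillation of $\na U$ on the scale $1/R$.} Fix $y_0$, center all balls there, and put $a_0=a_\infty(y_0)$. For $r\le1$, let $P_r$ be the mean of $\na U$ over $B_r$, and let $\Phi(r)=\av{\na U-P_r}{B_r}$.

A segment meets the ball $\{|F|<R_0\}$ in a set of length at most $2R_0$. Therefore \eqref{mean} and (H3) give
\[
|A(y_0,F)-A(y_0,P)-a_0(F-P)|\le\delta_0|F-P|+4\lambda R_0\qquad\text{for all }F,P .
\]
In $B_r$ we have $\dv(a_0\na U)=\tilde h_0-\dv g$, where
\[
g=A(y,\na U)-A(y_0,P_r)-a_0(\na U-P_r).
\]
By Step 1, $|A(y,\na U)-A(y_0,\na U)|\lesssim rK$ in $B_r$. Hence
\[
\av g{B_r}\le\delta_0\Phi(r)+C(1+rK).
\]

Let $U'\in U+H_0^1(B_r)$ solve $\dv(a_0\na U')=0$. This equation has constant coefficients. So for $\tau\le\frac12$, the mean square oscillation of $\na U'$ on $B_{\tau r}$ is at most $C(d,\lambda)\,\tau\av{\na U'-P_r}{B_r}$. Estimating $U-U'$ by \eqref{H10}, we obtain
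\[
\Phi(\tau r)\le C_1\bigl(\tau+\tau^{-d/2}\delta_0\bigr)\Phi(r)+C_\tau(1+rK),
\]
where $C_1$ depends only on $d$ and $\lambda$. Choose $\tau\le\frac12$ with $4C_1\tau^\alpha\le1$, and set $\delta_0=\tau^{1+d/2}$. Then
\[
\Phi(\tau r)\le\tfrac12\tau^{1-\alpha}\Phi(r)+C(1+Kr^{1-\alpha}).
\]
Since $\Phi(1)\lesssim K$, induction gives $\Phi(r)\lesssim1+Kr^{1-\alpha}$ for $r=\tau^j$, and hence for all $r\le1$. In particular, $\Phi(1/R)\lesssim1$.

\textbf{Step 3. Estimate of $\na V$.} Apply \eqref{DG} on $B_{1/R}$ to \eqref{diff}, after subtracting the mean of $\p_iU$. This gives
\[
R^{-\alpha}[\na U]_{\alpha,B_{1/(2R)}}\lesssim\Phi(1/R)+K/R\lesssim1 .
\]
By (H1), the same bound holds for $\bb$. So \eqref{schauder} applies to $V$ on $B_{1/(2R)}$, with a constant independent of $R$. Combining it with \eqref{morrey} between the radii $1/(2R)$ and $R$, we get
\[
|\na V(y_0)|\lesssim\av{\na V}{B_{1/(2R)}}+1\lesssim(R^2)^{1-\alpha}.
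\]
As $y_0$ is arbitrary, the lemma is proved.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}

\begin{proof}
\textbf{Step 1. The threshold.} By the Borel--Cantelli lemma, there is almost surely a least integer $n_*\ge2$ such that $\Omega_n$ holds for all $n\ge n_*$. Moreover, $\PP[n_*>s]\le C_qs^{-q}$ for every $q$. Thus $\e_*=\min(\e_0,1/n_*)$ is a threshold for each deterministic $\e_0>0$. We take $\e_0$ small enough for the finitely many requirements made in this section, and let $\e<\e_*$.

\textbf{Step 2. Improvement of the ansatz.} Assume \eqref{ansatz}. For $t\le T'$, put
\[
U(y)=\e^{-1}u(t,\e y),\qquad V(y)=\e^{-1}u_1(t,\e y).
\]
By \eqref{two}, these functions satisfy the equations of Lemma \ref{small} with $\tilde h_k(y)=\e h_k(t,\e y)$. We take $R=L/2$. The condition on $\tilde h_k$ follows from \eqref{subpoly}. Each ball of radius $L/2$ lies in a ball of radius $L$ centered on $\Z^d$, so Proposition \ref{large} gives the remaining hypothesis, with $M=2^{d/2}M_*$. By Lemma \ref{small} and \eqref{param}, for small $\e$,
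\begin{equation}\label{improved}
\|\na u\|_{L^\infty}+\e^\alpha[\na u]_{\alpha,\R^d}+\|\na u_1\|_{L^\infty}\le C(\log n)^{\frac{2-2\alpha}{d-\alpha}}\le\tfrac12|\log\e|^\theta .
\end{equation}

\textbf{Step 3. Closure of the continuity argument.} The function $t\mapsto\|\na u_1(t)\|_{L^\infty}$ is continuous and vanishes at $t=0$. None of the smallness conditions on $\e$ depends on $T'$. Hence \eqref{improved} holds for all $t\le T$ with $t<T^\e$. By Lemma \ref{cont}, $T^\e>T$, and \eqref{lip} follows.

Proposition \ref{compare} now applies with $T'=T$ and gives the $L^2$ part of \eqref{rate}. The $L^\infty$ part, with any $\beta<2\beta_3/(d+2)$, follows from \eqref{lip} and the inequality
\[
\|v\|_{L^\infty}\lesssim\|v\|^{\frac2{d+2}}\|\na v\|_{L^\infty}^{\frac d{d+2}} .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm2}}

In this section $\sigma$ and $X_z$ are those of (R), and
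\[
\fl=|\log(\e\mu)|,\qquad n=\lceil1/(\e\mu)\rceil,\qquad L=(\log n)^{2/\sigma},\qquad\|g\|_*=\|g\|_{L^\infty}+\e^{1/2}[g]_{1/2,\R^d}.
\]
The event that $X_z\le L$ for all $|z|\le n^2$ fails with probability at most $Cn^{2d}\exp(-\log^2n)$. Since $n\ge1/\e$, the Borel--Cantelli argument above gives a threshold $\e_*$ such that this event holds for all $\e<\e_*$ and all $\mu\in(0,1)$. We may also require that $\e_*$ be less than a small deterministic constant.

\subsection{A linear estimate}

\begin{lemma}\label{linear}
Let $\e<\e_*$. Let $v$ be smooth and supported in $|x|\le\e n^2/2$, and suppose that $\dv(a(x/\e)\na v)=\dv g+h$ in $\R^d$. Then
\[
\|\na v\|_*\lesssim\fl^{\,1+d/\sigma}\bigl(\|g\|_*+\|h\|_{L^\infty}+\|\na v\|\bigr).
\]
\end{lemma}

\begin{proof}
Let $Y$ be the sum in parentheses. Note that $L^{d/2}\lesssim\fl^{d/\sigma}$. By \eqref{schauder} on balls of radius $\e$, it suffices to prove that
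\begin{equation}\label{cell}
\av{\na v}{B_\e(x)}\lesssim L^{d/2}\,\fl\,Y
\end{equation}
whenever $B_\e(x)$ meets the support of $v$. If $\e L\ge1$, this follows from $\av{\na v}{B_\e(x)}\lesssim\e^{-d/2}\|\na v\|$.

Suppose that $\e L<1$, and let $\e z$ be a point of $\e\Z^d$ nearest to $x$. Then $|z|\le n^2$. Put $B^j=B_{2^{-j}}(\e z)$ for $0\le j\le J$, where $\e L\le2^{-J}<2\e L$. Thus $J\lesssim\fl$ and $B_\e(x)\subset B^J$.

Let $v^j\in v+H_0^1(B^j)$ solve the homogeneous equation in $B^j$. By \eqref{H10}, $\av{\na(v-v^j)}{B^j}\lesssim Y$. The functions $v^0$ and $v^{j+1}-v^j$ solve the homogeneous equation in $B^0$ and $B^{j+1}$ respectively, and their gradients are $O(Y)$ in $\underline L^2$ of these balls. By (R), they are also $O(Y)$ in $\underline L^2(B^J)$. The decomposition
\[
v=v^0+\sum_{j<J}(v^{j+1}-v^j)+(v-v^J)\qquad\text{in }B^J
\]
therefore gives $\av{\na v}{B^J}\lesssim\fl\,Y$. Restricting to $B_\e(x)$ costs a factor $CL^{d/2}$, which proves \eqref{cell}.
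\end{proof}

\subsection{The proof of Theorem \ref{thm2}}

\begin{proof}
\textbf{Step 1. Ansatz and time derivatives.} Put $\Lambda=\mu\fl^\kappa$. Then $\mu\le\Lambda\le\fl^{-\kappa}\le1$ and $T_\mu=1/\Lambda$. Let $T'\le T_\mu$ with $T'<T^\e$, and assume that
\begin{equation}\label{ansatz2}
\|\na u(t)\|_*+\|\na u_1(t)\|_*\le\Lambda\qquad\text{for }t\le T'.
\end{equation}
Since $\Lambda T'\le1$, Proposition \ref{energy} gives $S_N(T')\le C_N\mu$ for every $N$. Define $h_0$ and $h_1$ by \eqref{two}, with $\mu f$ in place of $f$. Then \eqref{sup} gives
\[
\|h_0\|_{L^\infty}+\|h_1\|_{L^\infty}+\|\na u\|+\|\na u_1\|\lesssim\mu+\Lambda^{1-1/d}\mu^{1/d}\lesssim\Lambda\,\fl^{-\kappa/d}.
\]

\textbf{Step 2. Recovery of spatial regularity.} With $a^\e=a(x/\e)$, the equations \eqref{two} read $\dv(a^\e\na u_k)=\dv g_k+h_k$ for $k=0,1$, where
\[
g_0=a^\e\na u-A^\e(\na u),\qquad g_1=\bigl(a^\e-DA^\e(\na u)\bigr)\na u_1 .
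\]
The norm $\|\cdot\|_*$ is an algebra norm. So Taylor's formula, (H1) and \eqref{ansatz2} give $\|g_0\|_*+\|g_1\|_*\lesssim\Lambda^2$. For small $\e$, the solution is supported in
\[
|x|\le R_f+\lambda/\Lambda\le C/\mu\le\e n^2/2 .
\]
We can thus apply Lemma \ref{linear}. Since $\kappa/d=2+d/\sigma$, we obtain for small $\e$
\[
\|\na u\|_*+\|\na u_1\|_*\le C\fl^{\,1+d/\sigma}\bigl(\Lambda+\fl^{-\kappa/d}\bigr)\Lambda\le\frac{C\Lambda}{\fl}\le\frac\Lambda2 .
\]

\textbf{Step 3. Closure of the continuity argument.} This improves \eqref{ansatz2}, which therefore holds for all $t\le T_\mu$ with $t<T^\e$. By Lemma \ref{cont}, $T^\e>T_\mu$. The bounds in the theorem are \eqref{ansatz2} and the estimates $S_N\le C_N\mu$ of Step 1.
\end{proof}

\end{document}
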